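\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{main}}
\newtheorem*{birthm}{Theorem \ref{birational}}
\newtheorem*{varcor}{Corollary \ref{varieties}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\FI}{\mathrm{FI}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\gl}{\mathfrak{gl}}
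\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\tofib}{tofib}

\title{Noetherianity and Quadratic Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated twisted commutative algebra $B$ in characteristic zero is noetherian whenever the Krull dimension of $B(\kk^{n|n})$ is $O(n^2)$, whatever the degrees of its generators. We also show that the $i$th syzygies of its finitely generated modules are generated in degrees $O(i)$. The proof extends the derivatives and homogeneous layers of $\FI$-calculus to other twisted commutative algebras, and combines them with a birational invariance theorem that holds at every rate of growth.

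It follows that a variety of tensors parametrized naturally by vectors and matrices has equations and syzygies whose degrees are bounded independently of the dimension. Examples include the algebras of minors of a generic matrix and the moment varieties of Gaussian mixtures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Outline}

Arro's $\FI$-calculus \cite{Arro} derives representation stability from the structure of polynomial $\FI$-objects. The passage from calculus to stability rests on the noetherianity of $\FI$-modules, which are the modules over the twisted commutative algebra (tca) $\Sym(V)$. Whether every finitely generated tca in characteristic zero is noetherian is a central open problem of the subject. This is known for bounded tca's \cite{CEF,SS,Segre}, for the symmetric and exterior algebras on $\Sym^2$ and $\ext^2$, and for the bivariate algebra $\Sym(V\otimes W)$ \cite{NSS1,NSS2}. It is true topologically \cite{Draisma,Spectrum} and false in characteristic two \cite{Gan}.

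We organize the problem by growth rather than by the degrees of the generators. We say that a finitely generated tca $B$ has \emph{quadratic growth} if the Krull dimension of $B(\kk^{n|n})$ is $O(n^2)$. This class contains every tca finitely generated in degrees at most two. It is closed under quotients, tensor products, Rees algebras and finitely generated subalgebras, so it contains unbounded algebras with generators of arbitrarily large degree.

\begin{mainthm}
Let $B$ be a quotient of $A=\Sym(P)$, with $P$ of finite length. If $B$ has quadratic growth, then $B$ is noetherian. Every finitely generated $B$-module has a resolution by $A$-modules $A\otimes W_i$ with $W_i$ of finite length and of degree $O(i)$.
\end{mainthm}

We do not settle the problem for faster growth.

In Section~\ref{secgeneric} we call a graded algebra \emph{tempered} when its modules have resolutions of this kind, and we study the generic point of a minimal algebra that is not tempered. We define derivatives of modules, generalizing the derivative of an $\FI$-module, and show that a module agrees to top order with the one built from its highest Taylor coefficient.

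In Section~\ref{secdescent} we show that temperedness descends from the kernel of an invariant finite family of linear forms. The estimate that makes this possible is a square-root bound on the cohomology of complexes that generalize the homogeneous $\FI$-objects of \cite{Arro}. We read it off from work of Raicu and Weyman \cite{RW}. The idea of deducing noetherianity from finiteness of syzygies, and of using \cite{RW} for the purpose, is due to Nagpal, Sam and Snowden \cite{NSS1}.

In Section~\ref{secbirational} we address the fact that a parametrization of a tensor variety need not be proper, so that the variety has limit points which the parametrization misses. We show that temperedness passes to a birational subalgebra once it is known on proper closed subsets. Here an \emph{additive} class is one closed under quotients, tensor products, and the operation that takes a cone $X$ to the closure of $X-X$.

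\begin{birthm}
Let $\cC$ be an additive class of tempered algebras, and let $B$ be a domain with a birational extension in $\cC$. If $C\otimes B/J$ is tempered for every $C\in\cC$ and every ideal $J\neq0$, then $C\otimes B$ is tempered for every $C\in\cC$.
\end{birthm}

In Section~\ref{secquadratic} we prove that under quadratic growth one of these two results always applies. If there are no invariant linear forms, then the generic tensor is canonically a polynomial in finitely many bilinear forms, and this gives a birational extension. Theorem~\ref{main} follows, and with it a uniformity statement for ordinary varieties.

\begin{varcor}
Let $\Sym(P)\to\Sym(P')$ be a morphism of finitely generated tca's with $P'$ of degree at most two, and let $I_n$ be its kernel on $\kk^n$. There is a constant $c$ such that, for every $n$, the ideal $I_n$ has a free resolution whose $i$th term is generated in degrees at most $c(i+1)$.
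\end{varcor}

Draisma's theorem \cite{Draisma} bounds the degrees of set-theoretic equations for such a variety; the corollary bounds those of its ideal. It applies, for example, to the relations among the $t\times t$ minors of a generic matrix. Bruns, Conca and Varbaro conjectured that these are generated by quadrics and cubics \cite{BCV}, which is known for $t=2$ \cite{HPPRS}. We obtain a bound depending only on $t$.

\subsection{Review of twisted commutative algebras}

Fix a field $\kk$ of characteristic zero. A \emph{polynomial functor} is a functor
\[
M(V)=\bigoplus_{n\geq0}M[n]\otimes_{\Sy_n}V^{\otimes n},
\]
where $M[n]$ is a super vector space with an action of $\Sy_n$. The $n$th summand has \emph{degree} $n$. Such a functor can be evaluated on a super vector space, or on a free module over a commutative superalgebra. Polynomial functors form a semisimple tensor category $\Pol$, whose simple objects are the Schur functors $S_\lambda$ and their parity shifts.

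A \emph{tca} is a commutative algebra in $\Pol$. The sign rule is in force, so skew-commutative algebras are included. A tca $B$ is \emph{finitely generated} if it is a quotient of $\Sym(P)$ with $P$ of finite length, and a module is finitely generated if it is a quotient of $B\otimes W$ with $W$ of finite length. We call $B$ \emph{noetherian} if submodules of finitely generated modules are finitely generated.

The space $S_\lambda(\kk^{r|s})$ is nonzero exactly when $\lambda_{r+1}\leq s$, in which case we say that $\lambda$ lies in the \emph{$(r|s)$-hook}. These spaces are absolutely irreducible and pairwise non-isomorphic representations of $\gl_{r|s}$ \cite{BR}. A functor is \emph{bounded} if all its constituents lie in one hook. Tensor products of bounded functors are bounded.

Let $\VV=\kk^{\infty|\infty}$, with a fixed homogeneous basis, and let $\gl(\VV)$ be spanned by the elementary matrices. By the preceding paragraph, subfunctors of $M$ correspond to $\gl(\VV)$-stable subspaces of $M(\VV)$. If $x\in M(\VV)$ and $y\in N(\VV)$ involve disjoint sets of basis vectors, then $x\otimes y$ generates the tensor product of the subfunctors generated by $x$ and $y$.

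\subsection{Notation}

Except in Section~\ref{secconsequences}, everything carries an additional $\mathbb Z$-grading, the \emph{weight}, which is written as a subscript. An \emph{algebra} is a graded quotient of $A=\Sym(P)$, where $P$ has finite length and lies in weight one. We allow $P$ to have a summand of degree zero. Ideals and modules are graded, elements are taken to be homogeneous, and signs are suppressed. A \emph{domain} is a nonzero algebra in which a product of nonzero ideals is nonzero. We write $\fg$ for the sum of $\gl(\VV)$ and the line spanned by the weight derivation. A subspace is \emph{invariant} if it is $\fg$-stable.

For a complex $E$ of $A$-modules we write
\[
H^A_i(E)=\Tor_i^A(E,\kk)=H_i(E\otimes\ext^\bullet P).
\]
If the weights of $E$ are bounded below, then $E$ has a minimal free model with terms $A\otimes H_i^A(E)$. We write $\Sigma^eM(V)$ for the part of $M(V\oplus\kk^e)$ that is multilinear in the $e$ new basis vectors. If $M$ is a finitely generated module, then so is $\Sigma^eM$. A \emph{coordinate subspace} is the span of finitely many basis vectors of $\VV$.

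\section{Generic modules and their derivatives}\label{secgeneric}

\subsection{Tempered algebras}

\begin{definition}
A sequence $H_i$ of graded polynomial functors is \emph{small} if each has finite length, $H_i=0$ for $i\ll0$, and the largest weight in $H_i$ is $O(i)$. A complex $E$ with weights bounded below is \emph{tempered} if $H_*^A(E)$ is small. An algebra is \emph{tempered} if all its finitely generated modules are.
\end{definition}

\begin{observation}\label{basic}
We use the following facts freely.
\begin{enumerate}
\item Adding generators that act by zero tensors $H_*^A$ with an exterior algebra. Hence the definition does not depend on the presentation, and quotients of tempered algebras are tempered.
\item Tempered complexes are closed under shifts, cones, summands, and tensoring with functors of finite length.
\item If $M$ is finitely generated and $M/N$ is tempered, then $H_0^A(N)$ has finite length, so $N$ is finitely generated.
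\item If $P$ has degree zero, then $A$ is tempered. Indeed, the Koszul homology of a finitely generated module with respect to the even variables is finite-dimensional, and the odd variables add weight $j$ in homological degree $j$.
\end{enumerate}
\end{observation}

\begin{lemma}\label{critical}
Let $\cC$ be a class of algebras containing $\kk$, and let $B'$ be an algebra such that $C\otimes B'$ fails to be tempered for some $C\in\cC$. Then $B'$ has a quotient $B$ with the same property such that $B$ is a domain and $C\otimes B/J$ is tempered for all $C\in\cC$ and all ideals $J\neq0$.
\begin{proof}
Consider the ideals $I$ for which $B'/I$ has the stated property. If the union of a chain of them were not among them, it would be finitely generated by Observation~\ref{basic}(3), and so would belong to the chain. Zorn's lemma therefore gives a maximal $I$. Put $B=B'/I$. Suppose that $JJ'=0$ for nonzero ideals of $B$. Then $J$ is finitely generated, and any finitely generated $C\otimes B$-module $M$ is an extension of the tempered modules $M/JM$ and $JM$. This is a contradiction.
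\end{proof}
\end{lemma}

\subsection{The generic point}

For the rest of this section $B$ is a domain. The next lemma is essentially due to Snowden \cite{Spectrum}. We include a proof because we allow odd generators.

\begin{lemma}\label{nil}
The nilradical $\fn$ of $B(\VV)$ is prime, every even element outside $\fn$ is a nonzerodivisor, and $J(\VV)\not\subseteq\fn$ for every ideal $J\neq0$.
\begin{proof}
Let $\fn$ be any minimal prime. The kernel of $B(\VV)\to B(\VV)_\fn$ is invariant. If it is nonzero, there are homogeneous $f\neq0$ and $s\notin\fn$ with $sf=0$. By the Leibniz rule, each element of the $\fg$-module generated by $f$ is killed by a power of $s$. This applies to a copy $f'$ of $f$ on basis vectors disjoint from those of $s$. The nonzero ideals generated by $s^N$ and $f'$ then have product zero, which is impossible. So the localization is injective. Its maximal ideal is nil, and the first two claims follow.

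Suppose that $J(\VV)\subseteq\fn$, and let $f:V^{\otimes e}\to J$ be a nonzero morphism of either parity. We show by induction on $j$ that there is an $N_j$ with
\[
\prod_{i=1}^{N_j}f(v^i_1,\dots,v^i_j,u_{j+1},\dots,u_e)=0
\]
whenever all the arguments are distinct basis vectors, the $v$'s even and the $u$'s of any parity. For $j=0$ this is the nilpotence of finitely many elements. For the inductive step, take the product of $N$ factors at stage $j+1$, and let $\Sy_N$ permute the vectors $v^i_{j+1}$. By polarization, the product is killed by symmetrizing or antisymmetrizing any $N_j$ of these vectors. The partitions in the $\Sy_N$-module that it generates therefore have fewer than $N_j$ rows and columns, so it vanishes for $N\geq N_j^2$. The case $j=e$ says that the image of $f$ generates a nilpotent ideal, which is a contradiction.
\end{proof}
\end{lemma}

\begin{notation}
Let $K=B(\VV)_\fn$, a local ring with residue field $\kappa$. For a module $M$, put $M_K=K\otimes_{B(\VV)}M(\VV)$, and call $M$ \emph{torsion} if $M_K=0$. Put $V_K=K\otimes\VV$. A finitely generated proper ideal of $K$ is nilpotent and so has nonzero annihilator. Hence $K$-linearly independent elements of a free module remain independent over $\kappa$. In particular, a free submodule of a finitely generated $K$-module has finite rank.
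\end{notation}

\begin{lemma}\label{independent}
Let $\cM$ be a $K$-module with a compatible action of $\fg$. Elements of $\cM$ that are linearly independent in $\kappa\otimes_K\cM$ are linearly independent over $K$. In particular, $\cM$ is free if it is finitely generated.
\begin{proof}
By Lemma~\ref{nil}, the ring $K$ has no nonzero proper invariant ideal. So each nonzero element of $K$ is carried to a unit by some word in $\fg$. Given a nontrivial relation $\sum a_im_i=0$, choose a word $\xi$ of least length that carries some $a_i$ to a unit. The Leibniz rule gives the nontrivial relation $\sum\xi(a_i)m_i=0$ over $\kappa$. The last claim follows from Nakayama's lemma.
\end{proof}
\end{lemma}

The elimination in the next proof is the one introduced by Draisma \cite{Draisma}; compare the shift theorem of \cite{BDES}.

\begin{proposition}\label{free}
Let $M$ be finitely generated. There are a coordinate subspace $U$, an element $h\in B(U)\setminus\fn$, and a functor $W$ of finite length with a map $W(V)\to M(U\oplus V)$ that induces an isomorphism
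\[
B(U\oplus V)[1/h]\otimes W(V)\cong M(U\oplus V)[1/h].
\]
\begin{proof}
Write $\VV=U\oplus\VV'$. Consider data $U$, $h$ and $W=W'\oplus W''$ for which the induced map is surjective and the kernel of $\kappa\otimes W(\VV')\to\kappa\otimes_KM_K$ lies in $\kappa\otimes W''(\VV')$. Generators of $M$ give such data with $W'=0$. We decrease $W''$ in the lexicographic order on the lengths of its homogeneous parts, read from the top degree down.

Let $R$ be a simple summand of $W''$ of top degree $e$. If no element of the kernel has a component in $R$, we move $R$ into $W'$. Otherwise, let $N$ be the kernel of $B(U\oplus V)\otimes W(V)\to M(U\oplus V)$. For some $U'$ there is a $\nu\in N(U')$ whose $R$-component has a coefficient $h'\notin\fn$.

The part of $N(U'\oplus V)$ of degree $e$ in $V$ projects onto a subfunctor of $B(U\oplus U')\otimes R(V)$, which must have the form $L\otimes R(V)$. Applying the diagonal $U'\to U'\oplus U'$ to $\nu$ shows that $h'\in L$. Thus, once $h'$ is inverted, the summand $R(V)$ of $W(U'\oplus V)$ is not needed for generation. Replace $U$ by $U\oplus U'$, $h$ by $hh'$, $W'$ by $W'(U'\oplus-)$, and $W''$ by the complement of $R$ in $W''(U'\oplus-)$.

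Eventually $W''=0$. The map is then injective by Lemmas~\ref{nil} and~\ref{independent}.
\end{proof}
\end{proposition}

\begin{observation}\label{summand}
Let $M$ be finitely generated. If $M$ is torsion, then $W=0$, so $M$ is killed by the ideal generated by a power of $h$. In general $M_K$ is free. An invariant submodule of $M_K$ has the form $N_K$ with $N\subseteq M$, so it is a direct summand with free quotient.
\end{observation}

\subsection{Derivatives}

\begin{definition}
Let $\rho_n(M)$ be the total rank of the $K$-span of $M(\kk^{n|n})$ in $M_K$. If $M$ is finitely generated, then by Proposition~\ref{free} this is eventually a polynomial in $n$, whose degree is that of $W$. We call this the \emph{generic degree} $\delta(M)$, with $\delta(M)=-1$ for torsion $M$. For $N\subseteq M$ we have $\rho_n(N)=\rho_n(M)-\rho_n(M/N)$ for large $n$, so $\delta(N)$ is also defined. Note that $\delta(N)\leq0$ exactly when $N_K$ has finite rank.
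\end{definition}

\begin{definition}
The \emph{derivatives} $\Delta^eM$ are the $B$-modules with $\Sy_e$-action defined by
\[
M(V\oplus V')\otimes_{B(V\oplus V')}B(V)=\bigoplus_{e\geq0}\Delta^eM(V)\otimes_{\Sy_e}V'^{\otimes e}.
\]
They are right exact in $M$ and preserve finite generation. The diagonal $V\to V\oplus V$ induces $B$-linear \emph{Taylor maps}
\[
\theta_e:M\to\Delta^eM\otimes_{\Sy_e}V^{\otimes e}.
\]
\end{definition}

For $B=\Sym(V)$, these are the underived versions of the derivatives in \cite{Arro}.

\begin{proposition}\label{taylor}
Let $M$ be finitely generated, with $\delta(M)\leq e$.
\begin{enumerate}
\item We have $\delta(\Delta^jM)\leq e-j$ for $j\leq e$, and $\Delta^jM$ is torsion for $j>e$.
\item The kernel and cokernel of $\theta_e$ have generic degree less than $e$.
\item If $M\to M'$ is a map of finitely generated modules that induces $M_K\cong M'_K$, then it induces $(\Delta^eM)_K\cong(\Delta^eM')_K$.
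\end{enumerate}
\begin{proof}
In the notation of Proposition~\ref{free}, the module $\Delta^jM(U\oplus V)[1/h]$ is free on $\Sigma^jW(V)$. This gives (1).

Let $W^{\mathrm{top}}$ be the part of $W$ of degree $e$. On $U\oplus V$, after inverting $h$, the target of $\theta_e$ is free on $W^{\mathrm{top}}(U\oplus V)$. The composite of $\theta_e$ with the projection to the free module on $W^{\mathrm{top}}(V)$ is the identity on $W^{\mathrm{top}}(V)$. Both $W(V)$ and $W^{\mathrm{top}}(U\oplus V)$ differ from $W^{\mathrm{top}}(V)$ by functors of degree less than $e$. This gives (2).

In (3) the map is surjective by right exactness. Both sides have the same finite rank, because that rank is determined by the coefficient of $n^e$ in $\rho_n(M)=\rho_n(M')$.
\end{proof}
\end{proposition}

\begin{corollary}\label{degreezero}
If every finitely generated $B$-module of generic degree at most zero is tempered, then $B$ is tempered.
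\begin{proof}
We induct on $e=\delta(M)\geq1$. The target of $\theta_e$ is tempered because $\Delta^eM$ is, and its cokernel is tempered by induction. So its image is tempered. The kernel is therefore finitely generated, and hence tempered by induction.
\end{proof}
\end{corollary}

\section{Descent}\label{secdescent}

\subsection{A Grassmannian}

Fix $U=\kk^{r|s}$. We use an algebraic model for the cohomology of homogeneous bundles on the Grassmannian of quotients of rank $r|s$, in the spirit of the geometric technique of \cite{Weyman}.

\begin{definition}
A \emph{pair} is a finite-dimensional super vector space $V$ with a subspace $V'$ such that $Q=V/V'$ is isomorphic to $U$. Morphisms of pairs are linear maps that preserve the subspaces. Let $\cP$ be the category of graded strict polynomial functors on pairs. Its objects can be evaluated functorially on pairs of free modules over any commutative superalgebra.

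We have exact tensor functors $p^*:\Pol\to\cP$ and $\Phi:\cP\to\Pol$ given by
\[
p^*M(V'\subseteq V)=M(V),\qquad \Phi F(V')=F(V'\subseteq U\oplus V'),
\]
and $\Phi$ is faithful. Let $\Gamma$ be the right adjoint of $p^*$.
\end{definition}

\begin{recollection}\label{injectives}
The simple objects of $\cP$ are, up to shifts, the $S_\alpha Q\otimes S_\mu V'$ with $\alpha$ in the $(r|s)$-hook. For the pair $x=(X\subseteq U\oplus X)$ we have
\[
\Sym(\Hom(-,x)^*)\cong\Sym(Q\otimes U^*)\otimes\Sym(V\otimes X^*).
\]
By the Yoneda lemma, this object represents $F\mapsto F(x)^*$ in each degree. The Cauchy formula then shows that, for $\alpha$ in the hook, $S_\alpha Q\otimes S_\mu V$ is injective and
\[
\Gamma(S_\alpha Q\otimes S_\mu V)=S_\alpha\otimes S_\mu.
\]
In particular, tensoring with $p^*N$ preserves injectives and commutes with $R\Gamma$.

The map of pairs $(V'\subseteq V)\to(V\subseteq V\oplus Q)$ given by $v\mapsto(v,\bar v)$ embeds any $F$ in the object $F(V\subseteq V\oplus Q)$, which is a sum of these injectives. This embedding respects weights, finite length and tensor products. Iterating it gives a functorial injective resolution of $F$, which consists of $p^*A$-modules when $F$ is a $p^*A$-module. In that case $R\Gamma F$ is a complex of $A$-modules.
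\end{recollection}

\begin{lemma}\label{sqrt}
If $F\in\cP$ has degree $n$, then $R^j\Gamma F=0$ for
\[
j>(r+1)(s+1)+(r+s)\sqrt n.
\]
\begin{proof}
It suffices to treat $Q^{\otimes m}\otimes V'^{\otimes(n-m)}$. Using the sequence $0\to V'\to V\to Q\to0$, we reduce to tensor powers of $V'$ of degree at most $n$, and hence to $\ext^n(V'\otimes X)$ for a large even space $X$. This has an injective resolution with terms $\ext^{n-j}(V\otimes X)\otimes\Sym^j(Q\otimes X)$.

Put $a=r+1$ and $b=s+1$. Let $I\subseteq S=\Sym(V\otimes X)$ be the ideal generated by the summand indexed by the $a\times b$ rectangle. It is the sum of the summands outside the hook. Applying $\Gamma$ to our resolution therefore gives a Koszul complex of $S/I$, so that
\[
R^j\Gamma\,\ext^n(V'\otimes X)=\Tor^S_{n-j}(S/I,\kk)_n.
\]
By \cite[Theorem~3.1]{RW}, if $\Tor_i^S(I,\kk)_n\neq0$, then there are $q,e\geq0$ with
\[
n=(a+q)(b+q)+e,\qquad i\geq q^2+2q+e.
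\]
Thus $n-i\leq ab+(a+b-2)q$, and $q\leq\sqrt n$.
\end{proof}
\end{lemma}

\begin{remark}
Take $U=\kk$ and $m\geq n$. Resolving $V'$ by $V\to Q$ identifies the multilinear part of $R\Gamma(V'^{\otimes n}\otimes Q^{\otimes(m-n)})$ with
\[
\tofib_{S\subseteq n}\kk[\FI(S,m)].
\]
This is the value at $m$ of the homogeneous $\FI$-object $G_n$ of \cite{Arro}, with coefficients in $\kk$. In this case Lemma~\ref{sqrt} is an estimate on $G_n$ in its pre-stable range.
\end{remark}

\begin{proposition}\label{push}
Let $F$ be a $p^*A$-module. If $\Phi F$ is a finitely generated tempered $A(U\oplus-)$-module, then $R\Gamma F$ is tempered.
\begin{proof}
Put $T_m=H_m(F\otimes p^*\ext^\bullet P)$. Applying $\Phi$ shows that $T_m$ has finite length and lies in weights $O(m)$. Since $F$ is finitely generated, $T_m$ also lies in degrees $O(m)$.

The Koszul complex is bounded in each weight, so $H_i^A(R\Gamma F)$ is built from subquotients of the functors $R^{m-i}\Gamma T_m$, which have finite length. By Lemma~\ref{sqrt}, these vanish unless $m-i\leq c\sqrt{m+1}$ for a fixed $c$. This inequality forces $m\leq2i+c'$ for a fixed $c'$.
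\end{proof}
\end{proposition}

\begin{corollary}\label{bounded}
Every bounded finitely generated $A$-module $M$ is tempered.
\begin{proof}
Choose the hook so that it contains all constituents of $M$. Then $F=M(Q)$ is injective and $\Gamma F=M$. Moreover $\Phi F=M(U)$ is a module over $A(U)$, so it is tempered by Observation~\ref{basic}(4).
\end{proof}
\end{corollary}

\subsection{Descending along linear forms}

Let $B$ be a domain, and let $\cR\subseteq V_K$ be an invariant submodule whose quotient has finite rank $r|s$. Let $\cK$ be the category of $K$-modules with $\fg$-action of the form $M_K$, where $M$ is any $B$-module. The functor $M\mapsto M_K$ has a right adjoint $\mathbf S$, which takes the largest graded polynomial subrepresentation, and $(\mathbf S\cM)_K=\cM$. Thus $\cK$ is the Serre quotient by the torsion modules, and in particular it is a Grothendieck category.

Evaluation on the pair $\cR\subseteq V_K$ is an exact tensor functor
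\[
\ev:\cP\to\cK,\qquad\ev(p^*N)=K\otimes N(\VV).
\]
It is exact because a basis adapted to $\cR$ identifies it with $K\otimes\Phi(-)(\VV)$. It takes values in $\cK$ because $\fg$ acts on the pair and every object of $\cP$ is a subquotient of some $p^*N$.

\begin{definition}
Let $\cI\subseteq p^*B$ be the largest subobject such that $\ev\cI$ is killed by the multiplication $K\otimes B(\VV)\to K$. It is an ideal. We put $B^\cR=\Phi(p^*B/\cI)$, which is a quotient of $B(U\oplus-)$.
\end{definition}

\begin{theorem}\label{descent}
Let $C$ be an algebra such that $C\otimes B/J$ is tempered for all $J\neq0$. If $C(U\oplus-)\otimes B^\cR$ is tempered, then so is $C\otimes B$.
\begin{proof}
Present $C\otimes B$ as a quotient of $A$, and let $M$ be a finitely generated $C\otimes B$-module. Torsion will mean torsion over $B$. Finitely generated torsion modules are tempered, by hypothesis and Observation~\ref{summand}. Put $F=p^*M/\cI\,p^*M$. By Proposition~\ref{push}, the complex $G=R\Gamma F$ is tempered.

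Let $M_K\to\cM^\bullet$ be an injective resolution in the category of $K\otimes C(\VV)$-modules in $\cK$. Its terms are injective in $\cK$, since the forgetful functor has an exact left adjoint. Let $\ev_*$ be the right adjoint of $\ev$. It is lax monoidal, it preserves injectives, and $\Gamma\ev_*=\mathbf S$. Multiplication gives a map $\ev F\to M_K$, and hence a $p^*A$-linear map $F\to\ev_*\cM^\bullet$. In the derived category of $A$ we obtain maps
\[
M\to G\to R\Gamma\ev_*\cM^\bullet\simeq\mathbf S\cM^\bullet
\]
whose composite is the canonical one. The cone $T$ of this composite has torsion homology, and $H_t(T)=0$ for $t>1$.

Let $E$ be the cone of $M\to G$. The connecting map $H^A_{i+1}(E)\to H_i^A(M)$ factors through $H^A_{i+1}(T)$. It therefore suffices to show that $H_*^A(E)\to H_*^A(T)$ has small image. We prove this for every map $E\to T$ such that $T$ has torsion homology vanishing above degree $1$, and $H_i^A(E)$ has finite length for $i\leq1$ and vanishes for $i\ll0$.

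Since $E$ is bounded below, we may truncate $T$ and induct on the number of its nonzero homology modules. Let $H_t(T)$ be the lowest one. The minimal model of $E$ is finitely generated in homological degree $t$. So $E\to H_t(T)[t]$ factors through $N[t]$ for a finitely generated submodule $N$, which is tempered. The fiber $E'$ of $E\to N[t]$ satisfies the same hypothesis as $E$, and $E'\to T$ lifts to $\tau_{>t}T$. The image of $H^A_*(E)$ is an extension of a subquotient of $H_*^A(N[t])$ by the image of $H_*^A(E')$, and both of these are small.
\end{proof}
\end{theorem}

\begin{lemma}\label{progress}
If $\cR\neq V_K$, then the composite $B\to B(U\oplus-)\to B^\cR$ is not injective.
\begin{proof}
Write $V_K/\cR=E_K$, with $E$ a quotient of $B\otimes V$. Since $\delta(E)=0$, Proposition~\ref{free} gives a basis $e_a\in E(U_0)$ of $E_K$ and an identity $h^Nx=\sum\ell_a(x)e_a$ in $E(U_0\oplus\kk x)$, with $\ell_a\in\Sigma^1B(U_0)$. Substituting vectors of $\VV$ for $x$ shows that the $\ell_a/h^N$ are the coordinates of the map $V_K\to E_K$.

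So the elements of $\Sigma^1B(\VV)$ that vanish on $\cR$ form a nonzero invariant subspace $L(\VV)$. The image of $p^*L\otimes V'\to p^*B$ lies in $\cI$. Hence the image of $L\otimes V\to B$, which is nonzero, vanishes in $B^\cR$.
\end{proof}
\end{lemma}

\section{Birational invariance}\label{secbirational}

\begin{definition}
A \emph{birational extension} of a domain $B$ is an algebra $\tilde B$ with equivariant inclusions $B(\VV)\subseteq\tilde B(\VV)\subseteq K$. Like all our algebras, it is generated in weight one.

For an algebra $C$, let $C^\partial\subseteq C\otimes C$ be the subalgebra generated by the elements $\partial y=y\otimes1-1\otimes y$ with $y\in C_1$. A class of algebras is \emph{additive} if it contains $\kk$ and is closed under quotients, tensor products, and $C\mapsto C^\partial$.
\end{definition}

Geometrically, $B$ comes from $\tilde B$ by a linear projection. The first step below is related to Green's partial elimination ideals \cite{Green}. It makes the syzygies of high weight into a module supported on the base locus of the projection. We then show that this module vanishes by restricting it to the base locus.

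\begin{theorem}\label{birational}
Let $\cC$ be an additive class of tempered algebras, and let $B$ be a domain with a birational extension $\tilde B\in\cC$. If $C\otimes B/J$ is tempered for every $C\in\cC$ and every ideal $J\neq0$, then $C\otimes B$ is tempered for every $C\in\cC$.
\begin{proof}
Put $\tilde C=C\otimes\tilde B$. Let $P\subseteq Y$ be the weight one parts of $C\otimes B$ and $\tilde C$, and let $A=\Sym(P)$ and $S=\Sym(Y)$.

Let $M$ be a finitely generated $C\otimes B$-module. By Observation~\ref{basic}(3) we may divide by its $B$-torsion, and so assume that $M(\VV)\subseteq M_K$. Truncating and shifting weights, we may also assume that $M$ is generated in weight zero. Let $\tilde M=\tilde CM$, formed inside $M_K$. The module $(YM+M)/M$ is finitely generated and torsion, so there is a nonzero ideal $J\subseteq B$ with
\begin{equation}\label{conductor}
JYM\subseteq M_{\geq1}=PM.
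\end{equation}
For $c,l\geq0$ define
\[
R_{c,l}=Y^lM_c\ \subseteq\ \tilde R_{c,l}=\tilde M_{c+l}.
\]
These form $A\otimes S$-modules $R\subseteq\tilde R$, in which $A$ raises $c$ and $S$ raises $l$. The module $R$ is finitely generated, and $R_{*,0}=M$. The ideal $J$ will always act through $A$.

We will use the following remark several times. Suppose that a module with a nonnegative bigrading is tempered over a product $A'\otimes A''$ of symmetric algebras, where $A'$ raises one index and $A''$ the other. Its minimal resolution shows that $H_i^{A'}$ lives where the index raised by $A'$ is $O(i)$. The same is then true after taking Koszul homology in further variables from $A''$.

\smallskip
\emph{Step 1: moving the syzygies.} For $l\geq1$ there are inclusions $\iota:R_{c+1,l-1}\to R_{c,l}$. Their cokernels form a finitely generated $A\otimes S$-module $D$, which is killed by $J$ because of \eqref{conductor}. So $D$ is a module over $C\otimes B/J\otimes\tilde C$, and it is tempered. Thus $H^A_i(D)$ lives where $c=O(i)$. Discarding $R_{0,l-1}$ changes $H_i^A(R_{*,l-1})$ only in weights at most $i+1$. The long exact sequences therefore give a constant $a$ such that
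\begin{equation}\label{move}
H_i^A(M)_{c+l}\cong H_i^A(R)_{c,l}\qquad\text{whenever }c>a(i+1).
\end{equation}

\smallskip
\emph{Step 2: restricting to the base locus.} Put $O=\tilde C/P\tilde C$. The module $R\otimes O$ is bigraded, with the weight in $O$ counted in $l$. Write $S\otimes S=S'\otimes S''$, where $S'=\Sym(\partial Y)$ and $S''=1\otimes S$. We claim that there is a constant $b$ such that
\begin{equation}\label{base}
H_i^{A\otimes S'}(R\otimes O)_{c,l}=0\qquad\text{whenever }c>b(i+1)\text{ and }l>b(i+1).
\end{equation}
Let $E=S'\cdot(M\otimes1)$. We will bound $c$ for the quotient $(R\otimes O)/E$, and $l$ for $E$.

Filter $R\otimes O$ by the $A\otimes S'$-submodules $S''_{\leq m}E$. The part $\gr_{\geq1}$ of the associated graded is finitely generated over $A\otimes S'\otimes S''$, by the classes of the elements $x\otimes y$ with $x\in M_0$ and $y\in Y$. For $j\in J$, use \eqref{conductor} to write $jyx=\sum p_\nu x_\nu$ with $p_\nu\in P$ and $x_\nu\in M$. Since $P$ vanishes in $O$, we have
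\[
j(x\otimes y)=jyx\otimes1-\partial y\cdot(jx\otimes1)=\sum\partial p_\nu\cdot(x_\nu\otimes1)-\partial y\cdot(jx\otimes1)\in E.
\]
So $\gr_{\geq1}$ is a module over $C\otimes B/J\otimes\tilde C^\partial\otimes\tilde C$, and it is tempered. The filtration is finite in each bidegree. Hence $H_i^{A\otimes S'}((R\otimes O)/E)$ lives where $c=O(i)$.

Next, the action of $A$ on $\tilde R$ extends to an action of $\tilde C$ that raises $c$. Using this action, put $\tilde E=\tilde CE\subseteq\tilde R\otimes O$. This is a finitely generated $\tilde C\otimes\tilde C^\partial$-module, so it is tempered. Filter it by the submodules $\tilde C_{\leq m}E$. Now $\gr_{\geq1}$ is generated by the image of $YM_0\otimes1$, in bidegree $(1,0)$, and so is killed by $J$. It is therefore a finitely generated module over $C\otimes B/J\otimes\tilde C\otimes\tilde C^\partial$, and it is tempered. Hence $H_i^{S'}(\tilde E)$ and $H_i^{S'}(\tilde E/E)$ live where $l=O(i)$. The same follows for $H_i^{S'}(E)$, and then for $H_i^{A\otimes S'}(E)$. This proves \eqref{base}.

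\smallskip
\emph{Step 3: vanishing.} The $S$-module $O$ is tempered. Enlarge $b$ so that $H_m^S(O)$ lies in weights at most $b(m+1)$ for all $m$. Fix $i$, and let $c=(a+b+1)(i+1)$. Consider the complex of $S$-modules
\[
X=(R\otimes\ext^\bullet P)_{c,*},\qquad H_j(X)=H_j^A(R)_{c,*}.
\]
In homological degrees less than $c$, the action of $p\in P\subseteq S$ on $X$ is null-homotopic, through $x\mapsto\iota(p\wedge x)$. So $H_j(X)$ is an $O$-module for $j\leq i$.

The Koszul complex on $\partial Y$ resolves the diagonal of $S\otimes S$. We thus have a spectral sequence
\[
E^2_{m,j}=\Tor_m^S(H_j(X),O)\ \Longrightarrow\ H_{m+j}^{A\otimes S'}(R\otimes O)_{c,*},
\]
in which $E^2_{0,j}=H_j(X)$ for $j\leq i$. Let $u_j$ be the supremum of the indices $l$ that occur in $H_j(X)$. By \eqref{base}, for $j\leq i$ we have
\[
u_j\leq\max\Big(b(j+1),\ \max_{m\geq2}\big(u_{j-m+1}+b(m+1)\big)\Big).
\]
Induction gives $u_j\leq3b(j+1)$. By \eqref{move}, the functor $H_i^A(M)$ vanishes in weights greater than $(a+4b+1)(i+1)$. It has finite length in each weight, so $M$ is tempered.
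\end{proof}
\end{theorem}

\section{Quadratic growth}\label{secquadratic}

\subsection{Tensors built from bilinear forms}

\begin{definition}
Put $W_1=V$, $W_2=\Sym^2V$ and $W_3=\ext^2V$. For a polynomial functor $N$ of three variables, write $\bar N(V)=N(W_1,W_2,W_3)$. An algebra is \emph{$2$-bounded} if it is a quotient of $\bar D$, where $D$ is an algebra in functors of three variables that is bounded in each variable.
\end{definition}

The $2$-bounded algebras form an additive class. This class is closed under the shifts $C\mapsto C(U\oplus-)$, since $W_j(U\oplus V)=W_j(U)\oplus U\otimes W_1\oplus W_j$ for $j=2,3$. A shift enlarges only the hook in the first variable.

\begin{proposition}\label{twobounded}
Every $2$-bounded algebra is tempered.
\begin{proof}
Let $D$ lie in the $(r_j|s_j)$-hook in its $j$th variable. We induct on $r_2+s_2+r_3+s_3$. If $\bar D$ is not tempered, let $B=\bar D/\fp$ be given by Lemma~\ref{critical} with $\cC=\{\kk\}$. Give each $\WW_j=W_j(\VV)$ its monomial basis. The Lie superalgebra $\fh=\prod_j\gl(\WW_j)$ acts on $\bar D(\VV)$ by derivations.

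\smallskip
\emph{Case 1: $\fp(\VV)$ is stable under $\gl(\WW_2)$ and $\gl(\WW_3)$.} It is also stable under $\gl(\VV)$, so it is stable under $\fh$. We may thus assume that $B=\bar D$.

If $N$ is a finitely generated $D$-module, then $N(V,V,V)$ is tempered by Corollary~\ref{bounded}. Koszul homology commutes with substitution of functors, so $\bar N$ is tempered.

Let $M$ be finitely generated, with $\delta(M)=0$. Taking coordinates in Proposition~\ref{free} and clearing denominators gives a map $M\to B(U\oplus-)^m$ with torsion kernel. Its target is $\bar N$ for a $D$-module $N$. Let $M'$ be its image. Then $M'_K$ is spanned by $M'(U')$ for any sufficiently large coordinate subspace $U'$. Given an elementary matrix in $\fh$, we can choose $U'$ so that the matrix kills $\bar N(U')$. Hence $M'_K\subseteq\bar N_K$ is stable under $\fh$.

Generators of $M'$ therefore generate a finitely generated $D$-submodule $N'\subseteq N$ such that $\bar N'/M'$ is torsion. It follows that $M'$ is tempered, and then that $M$ is. By Corollary~\ref{degreezero}, $B$ is tempered, which is a contradiction.

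\smallskip
\emph{Case 2: otherwise.} The algebra $D$ is generated by finitely many multilinear forms, each slot of which takes one of the three variables. They extend to $K$-valued forms on the modules $W_j(V_K)$. Let $\cE_j$ be the quotient of $W_j(V_K)$ by the elements that give zero when placed in any slot of type $j$ of any generator. It is free by Observation~\ref{summand}.

Products of $n$ partial evaluations of generators separate the elements of $\cE_j^{\otimes n}$. These products vanish on the isotypic components outside the $(r_j|s_j)$-hook. So $\cE_j$ has even rank at most $r_j$ and odd rank at most $s_j$.

By assumption, for some $j\in\{2,3\}$ there are an $f\in\fp(\VV)$ and an elementary matrix $w\mapsto w'$ in $\gl(\WW_j)$ that carries $f$ out of $\fp(\VV)$. Differentiating $f$ with respect to $w$ gives a form $\psi\in\cE_j^*$ with $\psi(w')\neq0$. We view $\psi$ as a bilinear form on $V_K$, and claim that it has \emph{finite rank}, meaning that it is a finite sum of products of $K$-linear forms.

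Indeed, $w$ is a product of two basis vectors $v_1,v_2$. Differentiate the identity $f=0$ in $B$ with respect to $v_1$ and $v_2$, in new directions $x_1$ and $x_2$. The terms in which $x_1$ and $x_2$ occupy different slots have finite rank, because the $\cE_i$ do. The sum of the remaining terms has a nonzero multiple of $\psi$ as its symmetric or antisymmetric part. This proves the claim.

Let $\Psi\subseteq\cE_j^*$ be the invariant submodule of forms of finite rank. It is a direct summand by Lemma~\ref{independent}, so it is finitely generated. Let $\cR\subseteq V_K$ be the common kernel of its elements. The free module $V_K/\cR$ embeds in a finitely generated module, so it has finite rank. The image $\cE'$ of $W_j(\cR)$ in $\cE_j$ is invariant and is killed by $\psi$. It is therefore a direct summand of rank $r'|s'$ with $r'+s'<r_j+s_j$.

Substitute $W_j(V)\oplus W_j(V')$ for the $j$th variable of $D$, and map the result to $p^*B$ by addition. The components whose partition in $W_j(V')$ lies outside the $(r'|s')$-hook map into $\cI$, since the corresponding Schur functors kill $\cE'$. So $B^\cR$ is $2$-bounded with smaller hooks, and it is tempered by induction. By Theorem~\ref{descent}, $B$ is tempered, which is again a contradiction.
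\end{proof}
\end{proposition}

\subsection{A canonical decomposition}

The next proposition is the only place where we use the growth hypothesis. The freeness established in its proof is a relative of the theorem of Erman, Sam and Snowden on big polynomial rings \cite{ESS}.

\begin{proposition}\label{decomposition}
Let $B$ be a domain of quadratic growth. Suppose that $V_K$ has no proper invariant submodule with quotient of finite rank. Then $B$ has a $2$-bounded birational extension.
\begin{proof}
Let $\Omega$ be the module of K\"ahler differentials of $B$. Even elements of $K$ whose differentials are part of a basis of $\Omega_K$ have dual even derivations. These derivations descend to $\kappa$, so the elements are algebraically independent there. The even part accounts asymptotically for half of $\rho_n(\Omega)$ when $\delta(\Omega)>0$. Quadratic growth therefore gives $\delta(\Omega)\leq2$.

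Put $\cF_e=(\Sigma^eB)_K$. Substituting vectors of $\VV$ gives contraction maps $\cF_e\otimes_KV_K\to\cF_{e-1}$. In this way the elements of $\cF_e$ become $e$-linear forms on $V_K$. An element is determined by its values, as one sees by substituting basis vectors that it does not involve. Since the $\cF_e$ are free, contraction shows that the products $\cF_a\otimes_K\cF_b\to\cF_{a+b}$ are injective.

For $e\geq1$, the module $\Delta^e\Omega$ is the quotient of $\Sigma^eB$ by all products of forms of smaller degree. Proposition~\ref{taylor}(1) now gives three facts: every form is a sum of products of elements of $\cF_1$ and $\cF_2$; the quotient $\cF_2/\cF_1^{\otimes2}$ has finite rank; and $\delta(\Sigma^1B)\leq1$.

We next use the Taylor maps. The map $\theta_1:\cF_1\to\cN\otimes_KV_K$, where $\cN=(\Delta^1\Sigma^1B)_K$ has finite rank, has kernel and cokernel of finite rank. The common kernel of the linear forms in $\ker\theta_1$ is invariant of finite corank, so $\ker\theta_1=0$. The image of $V_K\to\Hom_K(\cN,\operatorname{coker}\theta_1)$ has finite rank, so $\operatorname{coker}\theta_1=0$. Thus
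\[
\cF_1\cong\cN\otimes_KV_K.
\]
By Proposition~\ref{taylor}(3), the map $\theta_2$ is then an isomorphism for $\cF_1^{\otimes2}$, as it is for $\cN^{\otimes2}\otimes_KV_K^{\otimes2}$. The product $\Sigma^1B\otimes_B\Sigma^1B\to\Sigma^2B$ induces an isomorphism on $(\Delta^2-)_K$, since the induced map is surjective and the ranks agree. So the kernel $\cQ$ of $\theta_2$ on $\cF_2$ satisfies
\[
\cF_2=\cF_1^{\otimes2}\oplus\cQ.
\]
It is invariant, of finite rank, and stable under exchanging the two arguments.

For a partition $\pi$ of $\{1,\dots,e\}$ into singletons and pairs, let $\cF_\pi$ be the tensor product of a copy of $\cF_1$ for each singleton and a copy of $\cQ$ for each pair. Multiplication gives an equivariant surjection $\bigoplus_\pi\cF_\pi\to\cF_e$. We show by induction on $e$ that it is injective. Given a relation, choose two arguments and contract all the others. The terms in which the chosen arguments do not form a pair land in $\cF_1^{\otimes2}$. So the terms in which they do form a pair sum to zero in $\cQ\otimes_K\cF_{e-2}$, and they vanish by induction. Only the term consisting of singletons remains, and it vanishes because products are injective.

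Finally, $B_1$ is spanned by the images of finitely many morphisms $T:V^{\otimes e}\to B_1$. Each defines an element of $\cF_e$ of weight one that is killed by $\gl(\VV)$, and the same holds for its components $T_\pi$. If $\pi$ has a singleton, then $\cF_\pi$ has the form $\VV\otimes\cM$. Such a module has no nonzero element killed by $\gl(\VV)$, as one sees by applying an elementary matrix whose target is an unused basis vector. Hence
\[
T=\sum_\pi T_\pi,\qquad T_\pi\in\cQ^{\otimes e/2},
\]
where the sum runs over perfect matchings. The values of the $T_\pi$ generate a birational extension of $B$ inside $K$. It is $2$-bounded, because each $T_\pi$ is a multilinear form on $W_2\oplus W_3$ that factors in every slot through the module $\cQ^*$ of finite rank.
\end{proof}
\end{proposition}

\begin{theorem}\label{gradedmain}
Every algebra of quadratic growth is tempered.
\begin{proof}
Let $\cC_d$ be the class of quotients of algebras $C'\otimes C''$, where $C'$ is $2$-bounded, and $C''$ has quadratic growth and is generated in degrees at most $d$. This class is additive and closed under shifts. We show by induction on $d$ that its members are tempered. For $d=0$ this is Proposition~\ref{twobounded}.

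Let $d\geq1$. Every member of $\cC_d$ is a quotient of some $C\otimes B$, where $C\in\cC_{d-1}$, and $B$ has quadratic growth and is generated in degree exactly $d$. Suppose that some such product is not tempered. By Lemma~\ref{critical}, we may assume that $B$ is a domain and that $C\otimes B/J$ is tempered for all $C\in\cC_{d-1}$ and all $J\neq0$.

Suppose that $V_K$ has a proper invariant submodule $\cR$ with quotient of finite rank. The algebra $B^\cR$ has quadratic growth, and it is generated by the image of $B$ together with a functor of degree less than $d$. By Lemma~\ref{progress}, the image of $B$ is $B/J$ with $J\neq0$. So $C(U\oplus-)\otimes B^\cR$ is tempered, and Theorem~\ref{descent} shows that $C\otimes B$ is tempered.

If there is no such $\cR$, then $B$ has a birational extension in $\cC_{d-1}$ by Proposition~\ref{decomposition}, and Theorem~\ref{birational} shows that $C\otimes B$ is tempered. In both cases we have a contradiction.
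\end{proof}
\end{theorem}

\subsection{Consequences}\label{secconsequences}

We now drop the weight grading.

\begin{theorem}\label{main}
Let $B$ be a quotient of $A=\Sym(P)$, with $P$ of finite length. If $B$ has quadratic growth, then $B$ is noetherian. Every finitely generated $B$-module has a resolution by $A$-modules $A\otimes W_i$ with $W_i$ of finite length and of degree $O(i)$.
\begin{proof}
Filter $B$, and a finitely generated module $M$, by the number of factors from $P$. The algebra $\gr B$ has the same Krull dimensions as $B$, so $\gr M$ is tempered by Theorem~\ref{gradedmain}. Its minimal resolution is generated in weights $O(i)$, and hence in degrees $O(i)$. Since $\Pol$ is semisimple and the filtration is bounded below, this resolution lifts to one of $M$. In particular, every finitely generated $B$-module is finitely presented, so $B$ is noetherian.
\end{proof}
\end{theorem}

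\begin{corollary}\label{varieties}
Let $\Sym(P)\to\Sym(P')$ be a morphism of finitely generated tca's with $P'$ of degree at most two, and let $I_n$ be its kernel on $\kk^n$. There is a constant $c$ such that, for every $n$, the ideal $I_n$ has a free resolution whose $i$th term is generated in degrees at most $c(i+1)$.
\begin{proof}
The image has quadratic growth. Evaluate its resolution on $\kk^n$.
\end{proof}
\end{corollary}

Taking the $t\times t$ minors of a bilinear form gives the bound for algebras of minors stated in the introduction. Permanents and Pfaffians of a fixed size are covered in the same way. Another example is given by the moments of order at most $d$ of a mixture of $m$ Gaussians on $\kk^n$ \cite{AFS}. These are natural polynomials in the weights, means and covariance matrices. So the relations among them, and the syzygies of each order, are generated in degrees bounded independently of $n$.

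\begin{corollary}[Artin--Rees]
Let $B$ have quadratic growth, let $I$ be an ideal, and let $N\subseteq M$ be finitely generated modules. Then $I^{n+1}M\cap N=I(I^nM\cap N)$ for all large $n$.
\begin{proof}
The ideal $I$ is finitely generated, so $\bigoplus I^nt^n$ is a finitely generated subalgebra of $B[t]$. It has quadratic growth, so the module $\bigoplus(I^nM\cap N)t^n$ is finitely generated.
\end{proof}
\end{corollary}

\section{Further questions}

Theorems~\ref{descent} and~\ref{birational} assume nothing about growth. What stops our argument at cubic growth is Proposition~\ref{decomposition}. For example, in a quintic $q_1c_1+q_2c_2$ the cubics can be changed by $(q_2\ell,-q_1\ell)$ for any linear form $\ell$, so they are canonical only modulo the quadrics. Is there a version of Theorem~\ref{descent} for the Grassmannian of quotients of $V^{\otimes e}$?

Our bounds are not explicit. Can they be made effective enough to bear on the conjecture of \cite{BCV}? We would also like to know whether the largest weight in $H_i^A(M)$ is always $i+O(\sqrt i)$, as it is for the rectangular ideals of \cite{RW}.

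Finally, we used only the top Taylor coefficient of a module. It would be interesting to construct the whole Taylor tower over a domain $B$, and to recover the generic category of $B$ from its coefficients, as is done for $\FI$ in \cite{Arro}.

\end{document}
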